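\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.15in]{geometry}
\newcommand{\C}{\mathbf{C}}
\newcommand{\db}{\overline{\partial}}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dist}{dist}
\newtheorem*{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newcommand{\step}[1]{\bigskip\noindent\textbf{#1.}}
\title{A second main theorem in symplectic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{second main theorem, Kobayashi hyperbolicity, Donaldson hypersurfaces}
\subjclass[2020]{32H30, 32Q45, 32Q65}

\begin{document}

\begin{abstract}
We prove a second main theorem, truncated at level one, for pseudoholomorphic
curves and random Donaldson hypersurfaces. The symplectic analogue of
Kobayashi's conjecture follows: in large degree these hypersurfaces and their
complements are hyperbolic.
\end{abstract}

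\maketitle

\section{Introduction}

Let $(X,\omega)$ be a closed symplectic manifold of dimension $2n\geq4$ with
$[\omega]$ integral, $J$ a compatible almost complex structure, and $D$ a
submanifold Poincar\'e dual to $k[\omega]$. An \emph{entire curve} is a non
constant map $f:\C\to X$ which is holomorphic for $J$, or for a structure close
to $J$. Homology suggests that $f$ should meet $D$ about $k$ times per unit of
area. To measure this, write $\Delta_t=\{|z|<t\}$ and
\[
T(f,r)=\int_1^r\Big(\int_{\Delta_t}f^*\omega\Big)\frac{dt}t,\qquad
N^+(f,r)=\int_1^r n^+(f|_{\Delta_t})\,\frac{dt}t .
\]
Here $n^+$ is the number of points of the source at which the curve crosses $D$
transversally and positively. In particular $N^+$ is at most the counting
function $N^{[1]}$ truncated at level one.

Suppose first that $X$ is projective and $D$ is a general hypersurface of large
degree $k$. Kobayashi conjectured that $D$ and $X\setminus D$ are hyperbolic.
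This is now known by work of Siu \cite{Siu}, Brotbek \cite{Br} and Brotbek--Deng
\cite{BD}; see \cite{GHX} for sharp degrees. The quantitative version is
Griffiths' conjecture, which in truncated form asks for
$(k-C)T\leq N^{[1]}+o(T)$. Such an inequality is proved in \cite{HVX},
\cite{BD} with coefficient $1$ in front of $T$.

Both problems make sense in symplectic geometry, where Gromov \cite{Gr} has
called for a theory of hyperbolicity. Indeed Donaldson \cite{Do} constructs
hypersurfaces $D$ of all large degrees $k$ in any $X$. They are complex for a
structure $J_k$ tamed by $\omega$ with $|J_k-J|=O(k^{-1/2})$. One has to move $J$,
since a generic structure has no complex hypersurface when $n\geq3$. But there
are no holomorphic functions, hence no jet differentials. The known theorems of
Picard type concern the almost complex projective plane. There hyperbolic
embedding is an open condition \cite{DI}, it holds for the complement of five
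lines \cite{Du}, and four lines are treated in \cite{Sa}.

We treat an arbitrary $X$. The role of the general hypersurface is played by a
\emph{random Donaldson hypersurface}. It is obtained from any Donaldson section by
adding peak sections with small independent coefficients. The precise
definitions of $D$ and $J_k$ are given in Section 2.

\begin{corollary}
Let $D$ be a random Donaldson hypersurface of degree $k$. There is a constant $C$
such that the following holds with probability tending to $1$ as $k\to\infty$.

\noindent\textup{(a)} For $r$ outside a set of finite measure for $dr/r$, every
entire curve $f$ satisfies
\begin{align*}
\big(k-C(\log k)^{17}\big)\,T(f,r)&\leq N^+(f,r)+o(T(f,r))
&&\text{if $f$ is $J$-holomorphic,}\\
\big(k-C\sqrt k\,(\log k)^{17}\big)\,T(f,r)&\leq N^+(f,r)+o(T(f,r))
&&\text{if $f$ is $J_k$-holomorphic.}
\end{align*}
\textup{(b)} For the structure $J_k$, the hypersurface $D$ is Kobayashi hyperbolic
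and $X\setminus D$ is hyperbolically embedded in $X$.
\end{corollary}

Part (b) is the symplectic Kobayashi conjecture. Part (a) has the leading
coefficient predicted by Griffiths. We do not reach a bounded loss in this
coefficient, and our lower bound on $k$ is not explicit.

It follows that \emph{for each $m\geq2$, every finitely presented group is the
fundamental group of a closed symplectic $2m$-manifold carrying a tame hyperbolic
almost complex structure}. Indeed the group is $\pi_1(M)$ for a closed symplectic
$4$-manifold $M$ \cite{Go}, whose form can be taken integral. Apply (b) to
$X=M\times P^{m-1}(\C)$. Then $\pi_1(D)=\pi_1(X)$ by the Lefschetz theorem of
\cite{Do}.

Behind the corollary lies an inequality for bordered curves, in the manner of
Ahlfors. Let $g$ be the metric defined by $\omega$ and $J$, and fix a constant
$B$. A smooth almost complex structure $J'$ is \emph{admissible} if
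\[
\kappa:=\sup|J'-J|\leq Bk^{-1/2},\qquad \sup|\nabla J'|\leq B .
\]
We take $B$ large enough for $J$ and $J_k$ to be admissible. Let $S$ be a compact
connected Riemann surface with smooth, possibly empty, boundary, and put
$\chi^-=\max(0,-\chi(S))$. For a smooth map $f:S\to X$ we denote by $A$ its area
and by $L$ the length of its boundary, both counted with multiplicity.

\begin{theorem}
There is a constant $C$ such that, with probability tending to $1$ as
$k\to\infty$, a random Donaldson hypersurface of degree $k$ has the following
property. For every admissible $J'$ and every $J'$-holomorphic map $f:S\to X$,
\[
k\int_Sf^*\omega\ \leq\ n^+(f)+C(\log k)^{17}\Big((1+k\kappa)A+\chi^-+\sqrt k\,L\Big).
\]
\end{theorem}

For instance a closed $J_k$-holomorphic curve in $D$ has $n^+=0$, so its genus is
at least a constant times $kA/(\log k)^{17}$.

Let us deduce the corollary. Call $a(t)$ and $l(t)$ the area and the boundary
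length of $f|_{\Delta_t}$. Then $a(t)$ is comparable to $\int_{\Delta_t}f^*\omega$,
and $l(t)^2\leq Cta'(t)$. By the Cauchy--Schwarz inequality,
\[
\Big(\int_1^rl(t)\frac{dt}t\Big)^2\leq C\,T(f,r)\log\frac{a(r)}{a(1)} .
\]
Outside a set of finite measure for $dr/r$ we have $rT'\leq T^2$, hence
$a(r)\leq CT^2$, and the integral on the left is $o(T)$. So (a) is obtained by
integrating the theorem against $dt/t$.

By (a), for large $k$ every $J_k$-holomorphic entire curve crosses $D$
transversally somewhere. Thus it lies neither in $D$ nor in $X\setminus D$. Now (b)
means that the $J_k$-holomorphic unit discs in $D$, and those in $X\setminus D$,
have uniformly bounded derivative at the origin. If not, Brody's lemma (see
\cite{KO}) produces an entire curve as a limit of such discs. This curve lies in
$D$ or avoids $D$, because an intersection would otherwise be isolated and of
positive index, hence would persist. This contradiction proves (b).

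The proof of the theorem has two independent parts. The first is geometric. Most
of a curve is covered by embedded discs of bounded distortion, whose number is
controlled by $A$, $\chi^-$ and $L$. This is a version of Ahlfors theory close to
de Th\'elin's \cite{dT}, with the Gauss--Bonnet formula in place of holomorphic
projections. The second is probabilistic. There are so few essentially distinct
discs of this kind that none of them is almost tangent to $D$ at many places.
In the projective setting, Donaldson's construction was first used to obtain
hyperbolic hypersurfaces by Mohsen \cite{Mo}, and finite dimensional
approximation of discs is used in \cite{GHX} to bound the measure of the non
hyperbolic ones.

\section{Proof of the theorem}

From now on $k$ is large, $\lambda=\log k$, and \emph{all distances, norms and
areas, including $A$ and $L$, refer to the metric $kg$}. In this metric the
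curvature of $X$ is $O(1/k)$ and $|\nabla J'|\leq Bk^{-1/2}$. The letters $c,C$
denote positive constants independent of $k$, $J'$, $S$, $f$ and of the random
coefficients.

\step{The random hypersurface}
Let $\mathcal L$ be a hermitian line bundle with a connection of curvature
$-2\pi i\omega$. We use two facts from \cite{Do}, \cite{Au}. First, there are
$\eta>0$ and, for all large $k$, sections $\sigma$ of $\mathcal L^k$ such that
\begin{gather}
|\sigma|+|\nabla\sigma|+|\nabla^2\sigma|
+\sqrt k\,\big(|\db\sigma|+|\nabla\db\sigma|\big)\leq C,\label{ah}\\
|\partial\sigma|\geq\eta\quad\text{wherever}\quad|\sigma|\leq\eta .\label{tr}
\end{gather}
Here $\partial$ and $\db$ are taken with respect to $J$. We fix any such sequence.
Second, each $y\in X$ has peak sections $s_{y,0},\dots,s_{y,n}$ for which the left
hand side of \eqref{ah} is at most $Ce^{-c\dist(y,\cdot)^2}$. On the ball $B(y,2)$
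we have $|s_{y,0}|\geq c$, and the quotients $s_{y,j}/s_{y,0}$, $1\leq j\leq n$,
form a uniformly bilipschitz chart.

We cut off the peak sections between the radii $\lambda/2$ and $\lambda$, so that
they are supported in $B(y,\lambda)$. Since $e^{-c\lambda^2}$ is smaller than any
power of $1/k$, their estimates persist with a smaller $c$. Let $y$ run over a
maximal $1$-separated subset of $X$, and put
\[
s=\sigma+\sum_{y,j}a_{y,j}\,s_{y,j},\qquad D=s^{-1}(0).
\]
The $a_{y,j}$ are independent and uniformly distributed in a disc $\Delta_\epsilon$.
The radius $\epsilon>0$ is fixed and may be as small as we wish. We take it so
small that every such $s$ satisfies \eqref{ah} and \eqref{tr}, with new constants
$C$ and $\eta$. So $D$ is always a Donaldson hypersurface, isotopic to
$\sigma^{-1}(0)$.

To define $J_k$, let $Q$ be the right inverse of $\partial s$ of least norm on
$\{|s|\leq\eta\}$. Let $\theta$ be a fixed cut-off function supported in
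$[0,\eta^2)$ and equal to $1$ near $0$. Put
\[
\Psi=\mathrm{Id}+\theta(|s|^2)\,Q\circ\db s,\qquad J_k=\Psi^{-1}J\,\Psi .
\]
By \eqref{ah} and \eqref{tr}, both $\Psi-\mathrm{Id}$ and $\nabla\Psi$ are
$O(k^{-1/2})$. Hence $J_k$ is tame, and admissible for a suitable $B$. Near $D$ we
have $\partial s\circ\Psi=\nabla s$, so $\nabla s$ is complex linear for $J_k$. Thus
$D$ is a $J_k$-complex submanifold. Moreover the pull-back of $s$ to a
$J_k$-holomorphic curve is holomorphic near its zeros. This gives the positivity
of intersections used in the introduction.

\step{Covering a curve by discs}
Let $J'$ be admissible and $f:S\to X$ be $J'$-holomorphic and non constant. Its
interior critical points are isolated. Shrinking $S$ slightly, we may assume that
there are none on the boundary. We endow $S$ with the induced metric.

An \emph{$R$-disc} centered at $p\in S$ is a holomorphic map $\psi$ from $\Delta_R$
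to the interior of $S$ such that $\psi(0)=p$ and $h=f\circ\psi$ satisfies
\begin{equation}\label{bl}
\tfrac12|z-z'|\leq\dist(h(z),h(z'))\leq2|z-z'| .
\end{equation}
Let $F_R$ be the set of centers of $R$-discs. Suppose that $R/\sqrt k$ is small, so
that $h$ takes its values in a normal chart. The interior $L^p$ estimates for the
Cauchy--Riemann equation (see \cite{Sik}) bound $z\mapsto h(Rz)/R$ in
$W^{2,4}(\Delta_{1/2})$. In particular
\begin{equation}\label{ho}
|dh(z)-dh(z')|\leq C\,(|z-z'|/R)^{1/2}\quad\text{on }\Delta_{R/2}.
\end{equation}
For a small constant $c_0>0$ to be chosen below, put
\[
R_1=\lambda^4,\qquad R_2=\min(c_0\sqrt k,\ \kappa^{-1/2}),\qquad
E=\frac A{R_2^2}+\chi^-+L .
\]
Note that $R_2\geq ck^{1/4}\gg R_1$. In our new units the theorem reads
\begin{equation}\label{goal}
\int_Sf^*(k\omega)\leq n^+(f)+C\lambda^{17}E .
\end{equation}

\begin{lemma}\label{flat}
For $1\leq R\leq R_2$, the set of points at distance at most $2R$ from
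$S\setminus F_R$ has area at most $CR^2E$.
\end{lemma}

\begin{proof}
\emph{Curvature.} Let $I\!I$ be the second fundamental form of $f$, and $j$ the
complex structure induced by $J'$ on the normal bundle. Differentiating $J'w$ for a
tangent field $w$ gives $I\!I(v,J'w)=j\,I\!I(v,w)+O(k^{-1/2})$ for unit vectors
$v,w$. So, up to errors $O(k^{-1/2})$, the values of $I\!I$ on $(v,v)$, $(v,J'v)$,
$(J'v,J'v)$ are of the form $b$, $jb$, $-b$. By the Gauss equation the curvature
$K$ of $S$ satisfies
\begin{equation}\label{ga}
K\leq C/k-c\,|I\!I|^2 .
\end{equation}
Near a critical point $f(z)=z^mv+O(|z|^{m+1})$ in coordinates, with $v\neq0$ and
$m\geq2$ (see \cite{Sik}). The metric is there asymptotic to a cone of angle
$2\pi m$. We regard $K$ as a measure, with an atom $-2\pi(m-1)$ at such a point,
and write $K=K^+-K^-$. By \eqref{ga},
\[
M:=K^+(S)+2\pi\chi^-\leq CE .
\]

\emph{Parallel curves.} Suppose $\partial S\neq\emptyset$. Let $S_t$ be the set of
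points at distance more than $t$ from $\partial S$, and $\ell(t)$ the length of its
boundary. The inequality of Fiala and Hartman \cite{Fi}, \cite{Ha} states that for
almost every $t$ with $S_t\neq\emptyset$,
\[
\ell(t)\leq L+\int_0^t\big(K(S_u)-2\pi\chi(S_u)\big)\,du .
\]
Every component of $S\setminus S_u$ has at least two boundary curves, so
$\chi(S_u)\geq\chi(S)$. Therefore $\ell(t)+tK^-(S_t)\leq L+tM$, which gives for all
$t>0$
\begin{equation}\label{fi}
K^-(S_t)\leq L/t+M,\qquad \area(S\setminus S_t)\leq tL+t^2M .
\end{equation}
This argument is for smooth metrics, but \eqref{fi} remains true with our cones.
Indeed they can be rounded off with an arbitrarily small change in distances,
areas and $K^+(S)$, each atom being spread over a small disc. If $S$ is closed we
put $S_t=S$, and \eqref{fi} follows from the Gauss--Bonnet formula.

Let $\nu$ be the sum of the measure with density $|I\!I|^2$ and of unit masses at
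the critical points. By \eqref{ga} and \eqref{fi},
\begin{equation}\label{nu}
\nu(S_1)\leq CE .
\end{equation}

\emph{Small curvature gives a disc.} We claim that the following holds if $c_0$ is
small, $k\geq1/c_0$ and $R\leq c_0\sqrt k$. If the ball $B(p,R/c_0)$ of $S$ avoids
$\partial S$ and has $\nu$-mass less than $c_0$, then $p\in F_R$. We argue by
rescaling, as for minimal surfaces \cite{CS}.

Take a sequence of counterexamples with $c_0\to0$. Let $\rho(q)$ be the supremum
of the radii of discs centered at $q$, so $\rho(p)\leq R$. The ball contains no
critical point, hence $\rho$ is locally bounded below on it. Start from $q=p$.
As long as some point $q'$ within distance $\rho(q)/4c_0$ of $q$ has
$\rho(q')<\rho(q)/2$, replace $q$ by $q'$. We travel at most $R/2c_0$, so the
process stops.

Now rescale the metric so that $\rho(q)=1$. In normal coordinates at $f(q)$ the
metric and $J'$ converge in $C^1$ to those of $\C^n$. On balls around $q$ whose
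radii tend to infinity, we have $\rho\geq1/2$ and $\int|I\!I|^2\to0$. By the
$W^{2,4}$ estimate, the derivative of the tangent plane is locally bounded in
$L^4$. It tends to $0$ in $L^2$, hence in $L^3$. So the tangent planes converge,
locally in $C^{1/3}$, to a fixed complex line. Thus a neighborhood of $q$ is the
graph, over the disc of radius $10$ in this line, of a function tending to $0$ in
$C^{1,1/3}$. The complex structure of $S$, read on this disc, tends to the standard
one in $C^{1/3}$. It therefore has isothermal coordinates tending to the identity
in $C^1$ on $\Delta_3$. Eventually $\rho(q)\geq2$, a contradiction.

\emph{Conclusion.} Consider the points outside $F_R$ at distance more than $2R/c_0$
from $\partial S$. Choose among them a maximal family $P$ whose balls of radius
$R/c_0$ are disjoint. By the claim and \eqref{nu}, $P$ has at most $CE$ elements.
The set in the statement lies within distance $CR$ of $\partial S\cup P$. Remove from
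$S$ a small disc around each point of $P$, apply the second inequality of
\eqref{fi} to the remaining surface, and let these discs shrink. This bounds the
area by $CRL+CR^2(M+2\pi\operatorname{card}P)\leq CR^2E$.
\end{proof}

Call \emph{scale} a number $R=2^iR_1\leq c_0\sqrt k$, with $i\geq0$ an integer.
There are at most $\lambda$ scales.

\begin{lemma}\label{cover}
The set $F_{R_1}$ is covered by at most $C\lambda E$ sets $\psi(\Delta_{R/20})$, where
$\psi$ is an $R$-disc and $R\leq R_2$ is a scale.
\end{lemma}

\begin{proof}
For each scale $R\leq R_2/2$ choose a maximal $R/100$-separated subset of
$F_R\setminus F_{2R}$. For the scale in $(R_2/2,R_2]$ do the same with $F_R$. By
\eqref{bl}, the $R$-discs centered at these points give the required covering. At
a given scale the balls of radius $R/200$ around the chosen points are disjoint,
and each has area at least $cR^2$. Their total area is at most $CR^2E$. This
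follows from Lemma \ref{flat}, or from $A\leq R_2^2E$ at the last scale. So each
scale contributes at most $CE$ discs.
\end{proof}

\step{Counting the discs}
For a scale $R$, let $\mathcal H_R$ be the set of all smooth maps $h:\Delta_R\to X$
which satisfy \eqref{bl} and
\[
|\partial_xh+J\partial_yh|\leq2R^{-2}.
\]
This set depends neither on $s$ nor on $J'$. If $R\leq R_2$ then
$\kappa\leq R^{-2}$, so it contains $f\circ\psi$ for every $R$-disc $\psi$.

\begin{lemma}\label{net}
If $c_0$ is small, $\mathcal H_R$ has a subset $\mathcal N_R$ with at most
$e^{C\lambda^2}$ elements such that every $h\in\mathcal H_R$ is within distance
$C/R$ of some $h_0\in\mathcal N_R$, uniformly on $\Delta_{R/10}$.
\end{lemma}

\begin{proof}
Let $m=\lceil\lambda\rceil$ and let $z_1,\dots,z_m$ be the roots of $z^m=5^{-m}$.
Partition $X$ into at most $k^C$ pieces of diameter at most $1/R$. Sort the maps
$h$ according to the pieces containing the $m$ points $h(Rz_i)$. There are at most
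$k^{Cm}\leq e^{C\lambda^2}$ classes. It is enough to show that two maps $h,h_0$ in
the same class are $C/R$-close on $\Delta_{R/10}$.

They take their values in a common normal chart of radius $5R$. Put
$u(z)=h(Rz)/R$ and $u_0(z)=h_0(Rz)/R$ for $z\in\Delta_1$. In these rescaled
coordinates $J$ has Lipschitz constant $O(c_0)$. Choose real matrices $\Phi(z)$,
close to the identity and with Lipschitz constant $O(c_0)$, such that
$\Phi J(u)=i\Phi$. Subtracting the equations for $u$ and $u_0$, we find that the
bounded function $w=\Phi(u-u_0)$ satisfies $|\db w|\leq Cc_0|w|+CR^{-2}$. So
\[
\db w=\Gamma w+e,\qquad |\Gamma|\leq Cc_0,\quad|e|\leq CR^{-2},
\]
for a measurable complex matrix $\Gamma$. We now use the similarity principle. The
Cauchy transform is bounded on $L^\infty(\Delta_1)$ and $c_0$ is small, so a Neumann
series gives a matrix $G$ with $\db G=\Gamma G$ and $|G-\mathrm{Id}|\leq1/2$. Then
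$\db(G^{-1}w)=G^{-1}e$. Hence
\[
G^{-1}w=H+O(R^{-2}),
\]
where $H=\sum b_lz^l$ is holomorphic and bounded by $C$ on $\Delta_1$.

By the choice of the classes, $H(z_i)=O(R^{-2})$ for all $i$. Take the discrete
Fourier transform of these values. As $|b_l|\leq C$ and $5^{-m}\leq R^{-2}$, we get
$|b_l|\,5^{-l}\leq CR^{-2}$ for $l<m$. Summing the series gives $H=O(R^{-2})$ on
$\Delta_{1/10}$. The same bound follows for $u-u_0$.
\end{proof}

\step{Tangencies are rare}
Let $R$ be a scale and $\delta=R^{-1/2}$. For $h\in\mathcal H_R$, say that
$z\in\Delta_{R/20}$ is \emph{degenerate} if
\[
|s\circ h|\leq C_1\delta^2\quad\text{on the disc of center $z$ and radius $3\delta$.}
\]
The constant $C_1$ is the one provided by the next lemma.

\begin{lemma}\label{deg}
There is $C_1$ with the following property. Let $h=f\circ\psi$ for an $R$-disc
$\psi$ with $R\leq R_2$. Then $z\in\Delta_{R/20}$ is degenerate in each of these two
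cases:

\textup{(i)} $h(z)\in D$, and this intersection is not positive and transverse;

\textup{(ii)} $|s\circ h|\leq\delta^2$ at $z$ and at some point at distance $\delta$
from $z$.
\end{lemma}

\begin{proof}
Trivialize $\mathcal L^k$ by radial parallel transport from $h(z)$. Write the
derivative of $s\circ h$ at $z$ as $v\mapsto av+b\bar v$. By \eqref{ah} and
admissibility, $b=O(k^{-1/2})=O(\delta)$. So \eqref{ah} and \eqref{ho} give
\[
s(h(z+v))=s(h(z))+av+O(\delta^2)\quad\text{for }|v|\leq3\delta .
\]
In case (i) we have $|a|\leq|b|$. In case (ii) the expansion itself shows that
$a=O(\delta)$. In both cases the right hand side is $O(\delta^2)$.
\end{proof}

\begin{lemma}\label{rare}
With probability tending to $1$ the following holds. For every scale $R$ and every
$h\in\mathcal H_R$, the degenerate points of $h$ are covered by at most $\lambda^2$
discs of radius $10\lambda$ centered in $\Delta_{R/20}$.
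\end{lemma}

\begin{proof}
Fix $h_0\in\mathcal N_R$ and a constant $C_2$. Let $\zeta$ be a point of the lattice
$\delta\mathbf Z^2$ such that $\zeta$ and $\zeta+\delta$ lie in $\Delta_{R/10}$. Put
$x=h_0(\zeta)$, $x'=h_0(\zeta+\delta)$, and consider the event
\[
\mathcal E_\zeta=\big\{\,|s(x)|\leq C_2\delta^2\ \text{ and }\ |s(x')|\leq C_2\delta^2\,\big\}.
\]
By \eqref{bl}, $x$ and $x'$ are at distance at least $\delta/2$, and they lie in
$B(y,2)$ for some point $y$ of our $1$-separated set. So for some $j$,
\[
|s_{y,0}(x)\,s_{y,j}(x')-s_{y,j}(x)\,s_{y,0}(x')|\geq c\,\delta .
\]
Condition on all the coefficients except $a_{y,0}$ and $a_{y,j}$. The pair
$(s(x),s(x'))$ then has a density at most $C\delta^{-2}$ on $\C^2$. The event
confines it to a set of volume $C\delta^8$, so
$\mathbf P(\mathcal E_\zeta)\leq C\delta^6$. The number of points $\zeta$ is at most
$CR^2\delta^{-2}=C\delta^{-6}$. Hence
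\[
\sum_\zeta\mathbf P(\mathcal E_\zeta)\leq C .
\]
Events attached to points at mutual distances at least $9\lambda$ are independent.
Indeed, by \eqref{bl} and the size of the supports of the peak sections, they
depend on disjoint sets of coefficients. So the probability that $N$ such events
occur together is at most $C^N/N!$. Take $N=\lceil\lambda^2\rceil$, and sum over
$h_0$ and $R$. By Lemma \ref{net} the total is at most
$\lambda e^{C\lambda^2}C^N/N!$. This tends to $0$, because
$\log N!\sim2\lambda^2\log\lambda$.

Suppose now that the conclusion fails for some $h\in\mathcal H_R$. Then $h$ has $N$
degenerate points at mutual distances at least $10\lambda$. The disc of radius
$3\delta$ around each of them contains a pair $\zeta,\zeta+\delta$ of lattice points.
Choose $h_0\in\mathcal N_R$ within $C/R=C\delta^2$ of $h$. Since $\nabla s$ is
bounded, the $N$ corresponding events all occur for $h_0$, provided $C_2$ was
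taken large enough.
\end{proof}

\step{Counting the intersections}
We assume that $s$ satisfies the conclusion of Lemma \ref{rare}, which involves
neither $J'$ nor $f$, and we prove \eqref{goal}. Put
\[
\tau=1/R_1=\lambda^{-4},\qquad F=F_{R_1},\qquad U=\{|s\circ f|<\tau\}\subset S .
\]

First, \emph{a component $V$ of $U$ which meets $F$ is relatively compact in the
interior of $S$ and has diameter at most $C\lambda^3$}. Indeed take an $R_1$-disc
$\psi$ centered at a point of $V$. Suppose that a path in $\psi^{-1}(U)$ joins $0$ to
the circle $|z|=21\lambda^3$, and stop it when it first reaches this circle. It lies
in $\Delta_{R_1/20}$. All its points are degenerate by Lemma \ref{deg} (ii), since
$\delta^2=\tau$ at this scale. But it cannot be covered by $\lambda^2$ discs of radius
$10\lambda$. So $V\subset\psi(\Delta_{21\lambda^3})$.

Next we concentrate the form $k\omega$ near $D$. Outside $D$ the real form
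$\alpha=\frac1{2\pi}\operatorname{Im}(\nabla s/s)$ satisfies $d\alpha=-k\omega$. Let
$\beta$ be a smooth function of $|s|$ with values in $[0,1]$, equal to $0$ for
$|s|\leq\tau/4$ and to $1$ for $|s|\geq\tau/2$, with $|d\beta|\leq C/\tau$. The form
\[
\Theta=k\omega+d(\beta\alpha)=(1-\beta)\,k\omega+d\beta\wedge\alpha
\]
is smooth and supported in $\{|s|\leq\tau/2\}$. By \eqref{ah},
\[
|\beta\alpha|\leq C\lambda^4,\qquad|\Theta|\leq C\lambda^8 .
\]
Let $\varphi=\min(1,\dist(\cdot,S\setminus F))$, with $\varphi=1$ if $F=S$. This is a
Lipschitz function vanishing on $\partial S$. Let $W$ be the set of points within
distance $2R_1$ of $S\setminus F$. By Lemma \ref{flat}, $\area(W)\leq C\lambda^8E$.
Both $1-\varphi$ and $d\varphi$ vanish outside $W$, so Stokes' formula gives
\begin{equation}\label{st}
\int_Sf^*(k\omega)\leq\int_S\varphi\,f^*\Theta+C\lambda^{12}E .
\end{equation}
The integral on the right is a sum over the components $V$ of $U$ meeting $F$.
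Those contained in $W$ contribute at most
$C\lambda^8\area(W)\leq C\lambda^{16}E$. On each of the others $\varphi=1$ and
$V\subset F$, since the diameter of $V$ is less than $R_1$. They are of two kinds.

Suppose that $V$ contains an intersection with $D$ which is not positive and
transverse. By Lemma \ref{deg} (i), this is a degenerate point of one of the
$C\lambda E$ discs of Lemma \ref{cover}. By Lemma \ref{rare} and the bound on
diameters, all such components lie in a union of at most $C\lambda^3E$ balls of radius
$C\lambda^3$. Each of these balls is contained in one of our discs, because
$\lambda^3\ll R_1$, so its area is at most $C\lambda^6$. Altogether these components
contribute at most $C\lambda^8\cdot\lambda^6\cdot\lambda^3E=C\lambda^{17}E$.

Suppose finally that all the intersections with $D$ in $V$ are positive and
transverse. They are then finite in number. Outside $D$ we have
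$\Theta=d((\beta-1)\alpha)$, and $(\beta-1)\circ f$ has compact support in $V$. The
integral of $f^*\alpha$ over a small circle around an intersection point tends to
$1$. By Stokes' formula $\int_Vf^*\Theta$ is exactly the number of these points.
So the components of this kind contribute at most $n^+(f)$.

Inserting the three contributions in \eqref{st} yields \eqref{goal}, and the
theorem is proved. \qed

\begin{thebibliography}{99}

\bibitem{Au} D. Auroux, \emph{Asymptotically holomorphic families of symplectic
submanifolds}, Geom. Funct. Anal. \textbf{7} (1997), 971--995.

\bibitem{Br} D. Brotbek, \emph{On the hyperbolicity of general hypersurfaces},
Publ. Math. IH\'ES \textbf{126} (2017), 1--34.

\bibitem{BD} D. Brotbek and Y. Deng, \emph{Kobayashi hyperbolicity of the
complements of general hypersurfaces of high degree}, Geom. Funct. Anal.
\textbf{29} (2019), 690--750.

\bibitem{CS} H. I. Choi and R. Schoen, \emph{The space of minimal embeddings of a
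surface into a three-dimensional manifold of positive Ricci curvature}, Invent.
Math. \textbf{81} (1985), 387--394.

\bibitem{DI} R. Debalme and S. Ivashkovich, \emph{Complete hyperbolic
neighborhoods in almost-complex surfaces}, Internat. J. Math. \textbf{12} (2001),
211--221.

\bibitem{dT} H. de Th\'elin, \emph{Sur la laminarit\'e de certains courants}, Ann.
Sci. ENS \textbf{37} (2004), 304--311.

\bibitem{Do} S. K. Donaldson, \emph{Symplectic submanifolds and almost-complex
geometry}, J. Differential Geom. \textbf{44} (1996), 666--705.

\bibitem{Du} J. Duval, \emph{Un th\'eor\`eme de Green presque complexe}, Ann. Inst.
Fourier \textbf{54} (2004), 2357--2367.

\bibitem{Fi} F. Fiala, \emph{Le probl\`eme des isop\'erim\`etres sur les surfaces
ouvertes \`a courbure positive}, Comment. Math. Helv. \textbf{13} (1941), 293--346.

\bibitem{Go} R. Gompf, \emph{A new construction of symplectic manifolds}, Ann. of
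Math. \textbf{142} (1995), 527--595.

\bibitem{Gr} M. Gromov, \emph{Spaces and questions}, Geom. Funct. Anal., Special
Volume, Part I (2000), 118--161.

\bibitem{GHX} B. Guo, L. Hou and S.-Y. Xie, \emph{Kobayashi hyperbolicity
conjecture}, arXiv:2612.13488.

\bibitem{Ha} P. Hartman, \emph{Geodesic parallel coordinates in the large}, Amer.
J. Math. \textbf{86} (1964), 705--727.

\bibitem{HVX} D. T. Huynh, D.-V. Vu and S.-Y. Xie, \emph{Entire holomorphic curves
into projective spaces intersecting a generic hypersurface of high degree}, Ann.
Inst. Fourier \textbf{69} (2019), 653--671.

\bibitem{KO} B. Kruglikov and M. Overholt, \emph{Pseudoholomorphic mappings and
Kobayashi hyperbolicity}, Differential Geom. Appl. \textbf{11} (1999), 265--277.

\bibitem{Mo} J.-P. Mohsen, \emph{Construction of negatively curved complete
intersections}, Duke Math. J. \textbf{171} (2022), 1843--1878.

\bibitem{Sa} B. Saleur, \emph{Un th\'eor\`eme de Bloch presque complexe}, Ann. Inst.
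Fourier \textbf{64} (2014), 401--428.

\bibitem{Sik} J.-C. Sikorav, \emph{Some properties of holomorphic curves in almost
complex manifolds}, in Holomorphic curves in symplectic geometry, Birkh\"auser,
Basel, 1994, 165--189.

\bibitem{Siu} Y.-T. Siu, \emph{Hyperbolicity of generic high-degree hypersurfaces
in complex projective space}, Invent. Math. \textbf{202} (2015), 1069--1166.

\end{thebibliography}

\end{document}
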